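\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gibbs}{\operatorname{Gibbs}}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\Orb}{\operatorname{Orb}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\mm{{\mathfrak m}}
\def\vep{\varepsilon}
\def\TT{{\mathbb T}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}

\title[Exponential mixing and partial hyperbolicity]{Exponential mixing for volume preserving partially hyperbolic diffeomorphisms}
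\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $r>1$, exponential mixing holds on a $C^1$ open and dense subset of the $C^r$ volume preserving partially hyperbolic diffeomorphisms, whatever the dimension of the center.

We also prove that an accessible $C^{1+\alpha}$ diffeomorphism of this kind mixes exponentially whenever its center exponents all have the same sign. For center bunched $C^2$ maps we allow both signs, provided that the center is two dimensional or the Oseledets splitting is dominated.

Without any hypothesis on the exponents, accessibility and center bunching imply exponential large deviations. On the other hand, for every $\alpha<1$ there is an accessible $C^{1+\alpha}$ example with one dimensional center which is not exponentially mixing.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

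The ergodicity of volume preserving partially hyperbolic diffeomorphisms is rather well understood. Burns and Wilkinson \cite{BW} derived it from accessibility and center bunching. Avila, Crovisier and Wilkinson \cite{ACW} proved that it holds on a $C^1$ open and dense set. Much less is known about the speed of mixing.

Let $M$ be a closed connected Riemannian manifold with a smooth probability measure $\vol$. A diffeomorphism $f$ is \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ non-trivial, such that for some metric and at every point
$$
\|Df|_{E^s}\|<\min\{1,\mm(Df|_{E^c})\},\qquad \max\{1,\|Df|_{E^c}\|\}<\mm(Df|_{E^u}).
$$
Here $\mm(A)=\|A^{-1}\|^{-1}$. We write $\PH^r_{\vol}(M)$ for the set of such $C^r$ diffeomorphisms that preserve $\vol$, and $C^{1+}$ for $C^{1+\alpha}$ with some $\alpha>0$. The map is \emph{accessible} if any two points are joined by a path made of finitely many arcs in leaves of the strong foliations $\cF^s$ and $\cF^u$.

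\begin{definition}\label{d.mixing}
We say that $f$ is \emph{exponentially mixing} if for every $\beta\in(0,1]$ there are $C,c>0$ such that, for all $\beta$-H\"older functions $\phi,\psi$ and all $n\ge0$,
$$
\Big|\int\phi\,(\psi\circ f^n)\,d\vol-\int\phi\,d\vol\int\psi\,d\vol\Big|\le Ce^{-cn}\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}.
$$
\end{definition}

Our starting point is a theorem of Yang \cite[Theorem A]{Y2}: an accessible $f\in\PH^2_{\vol}(M)$ with $\dim E^c=1$ and non-zero center exponent has exponential decay of correlations. Together with \cite{BB,DW}, it shows that exponential mixing is $C^1$ open and dense when the center is one dimensional. DeWitt and Dolgopyat \cite[Conjecture 1.8]{DD} conjectured that exponential mixing is open and dense among all volume preserving partially hyperbolic systems. Our first result proves this in the $C^1$ topology.

\begin{main}\label{m.dense}
For every $r>1$, the space $\PH^r_{\vol}(M)$ contains a $C^1$ open and dense subset of exponentially mixing diffeomorphisms.
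\end{main}

There is no assumption of center bunching or dynamical coherence, and no restriction on $\dim E^c$. The theorem upgrades the Bernoulli property of \cite[Theorem A$'$]{ACW} to an exponential rate. It relies on the blenders of that paper and on the theory of strong positive recurrence of Buzzi, Crovisier and Sarig \cite{BCS}.

\begin{remark}
In \cite{Y2} the observable $\psi$ is allowed to be in $L^\infty$. For an invertible map one has to require some regularity of both observables. Otherwise the uniform boundedness principle would give $\|\phi\circ f^{-n}-\int\phi\,d\vol\|_{L^1}\to0$, whereas this norm does not depend on $n$.
\end{remark}

\subsection{Accessible diffeomorphisms with non-zero exponents}
The next result extends Yang's theorem to higher dimensional centers, with no perturbation. Recall that $f$ is \emph{center bunched} if the metric can be chosen so that, in addition,
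$$
\|Df|_{E^s}\|<\frac{\mm(Df|_{E^c})}{\|Df|_{E^c}\|}\quad\text{and}\quad \frac{\|Df|_{E^c}\|}{\mm(Df|_{E^c})}<\mm(Df|_{E^u}).
$$
It is \emph{non-uniformly Anosov} if there is a dominated splitting $TM=E^-\oplus E^+$ such that, almost everywhere, the Lyapunov exponents are negative on $E^-$ and positive on $E^+$.

\begin{main}\label{m.access}
Let $f\in\PH^{1+}_{\vol}(M)$ be accessible. Then $f$ is exponentially mixing in each of the following cases:
\begin{itemize}
\item[(a)] on a set of positive volume, the center exponents are all negative or all positive;
\item[(b)] $f$ is $C^2$, center bunched and non-uniformly Anosov;
\item[(c)] $f$ is $C^2$ and center bunched, $\dim E^c=2$, and the center exponents of the volume are non-zero.
\end{itemize}
\end{main}

Yang's theorem is the case $\dim E^c=1$, $f\in C^2$ of item (a). In Theorems~\ref{m.dense} and~\ref{m.access} the volume is also Bernoulli, and H\"older observables satisfy the almost sure invariance principle (see Theorem~\ref{t.BCS}).

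Earlier results for systems with non-zero exponents go through a condition on \emph{all} Gibbs $u$-states, or on unstable disks. This is the case for mostly contracting and mostly expanding centers \cite{D1,AL,Y2}. It is also the case in the recent work of Carrasco, Obata, Saghin and Yang \cite{COSY}, which treats two dimensional centers that expand on average along every unstable disk. That paper is the closest to ours in method: it also combines strong positive recurrence with the semi-continuity of partial entropy, and it studies Gibbs states on the projectivized center bundle. With a different technique, Tsujii and Zhang \cite{TZ2} obtained exponential mixing near the time-one maps of generic volume preserving Anosov flows in dimension three.

\subsection{Gibbs $su$-states and large deviations}
We make no assumption on general Gibbs $u$-states. Since the volume is invariant, it is enough to control a much smaller set of measures.

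\begin{definition}
A \emph{Gibbs $su$-state} is an invariant probability measure which is a Gibbs $u$-state for both $f$ and $f^{-1}$.
\end{definition}

The idea of playing $f$ against $f^{-1}$ appears, for one dimensional centers, in \cite{Y1}. The following theorem needs no hypothesis on the exponents.

\begin{main}\label{m.su}
Let $f\in\PH^2_{\vol}(M)$ be accessible and center bunched. Then the volume is the only Gibbs $su$-state of $f$. Moreover, for every continuous $\phi$ and every $\vep>0$ there are $C,c>0$ such that
$$
\vol\Big\{x:\Big|\frac1n\sum_{j=0}^{n-1}\phi(f^jx)-\int\phi\,d\vol\Big|\ge\vep\Big\}\le Ce^{-cn}\quad\text{for all }n\ge1.
$$
\end{main}

\subsection{Vanishing center exponent}
One may hope to drop the hypothesis on the exponents from Theorem~\ref{m.access}(a). This is not possible, even for a one dimensional center.

\begin{main}\label{m.example}
For every $\alpha\in(0,1)$ there is an accessible $F\in\PH^{1+\alpha}_{\vol}(\TT^3)$, a circle extension of a linear Anosov map, which is not exponentially mixing.
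\end{main}

This should be compared with the exponential mixing of all $C^\infty$ mixing Anosov flows in dimension three \cite{TZ1}.

Three natural statements are not settled here. We do not prove density in the $C^r$ topology. We do not know whether the restriction $\dim E^c=2$ can be removed from Theorem~\ref{m.access}(c). Finally, we do not know whether Theorem~\ref{m.example} has a $C^2$ version.

\subsection{Structure of the paper}
In Section~\ref{s.pre} we reduce exponential mixing to a statement on measures that almost satisfy Pesin's entropy formula. Their limits are Gibbs $su$-states. Theorem~\ref{m.su} is proved in Section~\ref{s.su}. Section~\ref{s.spread} contains the main estimate, which says that such measures are almost spread along unstable disks of definite size. We apply it to center-unstable disks in Section~\ref{s.dense} to prove Theorem~\ref{m.dense}, and to the projectivized center bundle in Section~\ref{s.access} to prove Theorem~\ref{m.access}. Section~\ref{s.example} is independent of the others and contains the proof of Theorem~\ref{m.example}.

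\section{Preliminaries}\label{s.pre}

In Sections~\ref{s.pre} to~\ref{s.access}, $f$ belongs to $\PH^{1+}_{\vol}(M)$. We write $S_n\phi=\sum_{j<n}\phi\circ f^j$, $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. The basin $\cB(\mu)$ is the set of points whose forward empirical measures converge to $\mu$. The induced volume on a submanifold $W$ is $\vol_W$. For a lamination $\cW$, the open ball of radius $\rho$ around $x$ in its leaf is $\cW_\rho(x)$.

We use Pesin theory freely \cite{BP}. We also use that each bundle of a dominated splitting is H\"older continuous and has a \emph{plaque family} \cite[Theorem 5.5]{HPS}. This is a continuous, locally invariant family of embedded $C^1$ disks, one centered at each point and tangent to the bundle at that point.

\subsection{Gibbs $u$-states}
A \emph{Gibbs $u$-state} is an invariant probability measure whose conditional measures along $\cF^u$ are absolutely continuous. Let $\Gibbs^u(f)$ be the set of these measures. Items (1) and (2) below are in \cite[Section 11.2]{BDV}, and item (3) is in \cite{D2,CYZ}.

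\begin{proposition}\label{p.Gibbs}
\begin{itemize}
\item[(1)] $\Gibbs^u(f)$ is compact and convex, and contains $\vol$. Almost every ergodic component of a Gibbs $u$-state is a Gibbs $u$-state. The support of a Gibbs $u$-state is $\cF^u$-saturated.
\item[(2)] On the plaques of a foliation box, the conditional densities of a Gibbs $u$-state are uniformly bounded away from zero and infinity.
\item[(3)] For every H\"older function $\psi$ and every $\vep>0$, the volume of the set
$$
\Big\{\tfrac1nS_n\psi>\max_{\mu\in\Gibbs^u(f)}\int\psi\,d\mu+\vep\Big\}
$$
decays exponentially in $n$.
\end{itemize}
\end{proposition}

By (1), almost every ergodic component of a Gibbs $su$-state is a Gibbs $su$-state. If $f$ is accessible, \emph{every Gibbs $su$-state has full support}.

\subsection{Partial entropy and the entropy defect}
Let $\nu$ be an invariant probability measure, and let $\cW$ be $\cF^u$ or the Pesin unstable lamination. By \cite{LS} there is a measurable partition $\xi$ such that $f^{-1}\xi$ refines $\xi$ and, for almost every $x$, the atom $\xi(x)$ is a relatively compact neighborhood of $x$ in $\cW(x)$. The partial entropy is $h_\nu(f,\cW)=H_\nu(f^{-1}\xi\mid\xi)$. Put
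$$
\Delta^u(\nu)=\int\log|\det Df|_{E^u}|\,d\nu-h_\nu(f,\cF^u).
$$
For ergodic $\nu$, define the \emph{entropy defect}
$$
\Delta(\nu)=(\text{sum of the positive Lyapunov exponents of }\nu)-h_\nu(f).
$$
Since $f$ preserves volume, the exponents of $\nu$ add up to zero. Hence $\Delta(\nu)$ is the same for $f$ and $f^{-1}$.

\begin{proposition}\label{p.entropy}
\begin{itemize}
\item[(1)] {\rm(\cite{LY}, and \cite{Br} for $C^{1+}$ maps.)} If $\nu$ is ergodic, then $0\le\Delta^u(\nu)\le\Delta(\nu)$, and the entropy along the Pesin unstable lamination equals $h_\nu(f)$.
\item[(2)] {\rm(\cite{Y1,HHW}.)} The function $\Delta^u$ is non-negative and lower semi-continuous on the space of invariant measures.
\item[(3)] {\rm(\cite{L}.)} $\Delta^u(\nu)=0$ if and only if $\nu\in\Gibbs^u(f)$.
\end{itemize}
\end{proposition}

Applying this to $f$ and to $f^{-1}$, we obtain:

\begin{lemma}\label{l.limit}
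If $\nu_n$ are ergodic and $\Delta(\nu_n)\to0$, then every weak-$*$ limit of $(\nu_n)$ is a Gibbs $su$-state.
\end{lemma}

\subsection{Strong positive recurrence}
Let $E^-(x)$ and $E^+(x)$ be the stable and unstable Oseledets spaces of a hyperbolic measure. Its \emph{index} is $\dim E^-$. A \emph{$(\chi,\vep)$-Pesin block} is a set $\cP$ for which there is $K$ such that
$$
\max\big\{\|Df^k|_{E^-(f^ny)}\|,\ \|Df^{-k}|_{E^+(f^ny)}\|\big\}\le Ke^{-\chi k+\vep|n|}\qquad(y\in\cP,\ n\in\ZZ,\ k\ge0).
$$
Each ergodic hyperbolic measure is carried by a \emph{Borel homoclinic class}, and all measures on one class have the same index \cite[Section 1.4]{BCS}. We need the following theorem, stated here for the geometric potential, whose pressure at $\nu$ is $-\Delta(\nu)$.

\begin{theorem}[{\cite[Section 1.6]{BCS}}]\label{t.BCS}
Let $X$ be a Borel homoclinic class of a $C^{1+}$ diffeomorphism, carrying an ergodic measure $\mu$ with $\Delta(\mu)=0$. Suppose there is $\chi>0$ with the following property. For every $\vep>0$ there are a Borel $(\chi,\vep)$-Pesin block $\cP$ and $\Delta_0,\tau>0$ such that $\nu(\cP)>\tau$ for every ergodic $\nu$ on $X$ with $\Delta(\nu)<\Delta_0$.

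Then $\mu$ is isomorphic to the product of a Bernoulli scheme and a cyclic permutation of $p$ points, and H\"older observables satisfy the almost sure invariance principle. If $p=1$, then $\mu$ has exponential decay of correlations for H\"older observables.
\end{theorem}

Suppose that $\vol$ is ergodic and hyperbolic. We call $(\nu_n)$ an \emph{almost Pesin sequence} if the $\nu_n$ are ergodic hyperbolic measures with the index of $\vol$, and $\Delta(\nu_n)\to0$. Let $\nu^\pm$ be the image of $\nu$ in the Grassmannian bundle under $x\mapsto E^\pm(x)$. The next criterion is a variant of the one given in \cite{BCS} for measures of maximal entropy.

\begin{proposition}\label{p.criterion}
Suppose that $\vol$ is hyperbolic and is ergodic for every $f^k$, $k\ge1$. If $\nu_n^\pm\to\vol^\pm$ for every almost Pesin sequence, then $f$ is exponentially mixing.

If $f$ is non-uniformly Anosov, it is enough that $\nu_n\to\vol$ for every almost Pesin sequence.
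\end{proposition}

\begin{proof}
Let $X$ be the class of $\vol$; we discard the points that are not Lyapunov regular. By Pesin's formula, $\Delta(\vol)=0$. Fix $\chi>0$ such that $\vol$ has no exponent in $[-2\chi,2\chi]$, and put $A=\log\max\|Df^{\pm1}\|$. Given $\vep>0$, take $\eta>0$ with $2\eta(A+2\chi)\le\min\{\vep,\chi\}$. Let
$$
B=\big\{x\in X:\|Df^N|_{E^-(x)}\|\ge e^{-2\chi N}\text{ or }\|Df^{-N}|_{E^+(x)}\|\ge e^{-2\chi N}\big\}.
$$
The two inequalities define closed subsets of the Grassmannian bundles. Fix $N$ so large that these subsets have measure less than $\eta/8$ for $\vol^-$ and $\vol^+$ respectively. By the hypothesis, there is $\Delta_0>0$ such that $\nu(B)<\eta/4$ for every ergodic $\nu$ on $X$ with $\Delta(\nu)<\Delta_0$.

Let $\cP$ be the set of $y\in X$ such that all forward and backward Birkhoff averages of $1_B$ at $y$ are at most $\eta$. By the maximal ergodic inequality, $\nu(\cP)\ge1-2\nu(B)/\eta>1/2$ for those $\nu$.

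For $y\in\cP$, the segment $f^ny,\dots,f^{n+k}y$ visits $B$ at most $2\eta(|n|+k+1)$ times. Cut it into blocks of length $N$ and two shorter end pieces. For one of the $N$ ways of doing this, at most $2\eta(|n|+k+1)/N$ blocks start in $B$. Therefore
$$
\log\|Df^k|_{E^-(f^ny)}\|\le-2\chi k+(A+2\chi)\big(2N+2\eta(|n|+k+1)\big)\le\log K-\chi k+\vep|n|
$$
for a constant $K$. The bound on $E^+$ is symmetric, so $\cP$ is a $(\chi,\vep)$-Pesin block. Theorem~\ref{t.BCS} applies, and $p=1$ because $f^p$ is ergodic.

In the non-uniformly Anosov case, the spaces $E^\pm(x)$ of $\nu_n$ are given by the continuous bundles $E^\pm$. This proves the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{m.su}}\label{s.su}

In this section $f$ is $C^2$, accessible and center bunched, and $\mu$ is a Gibbs $su$-state. By Proposition~\ref{p.Gibbs}(2), the following holds for both strong foliations, for Borel sets $A,A'$ in a fixed foliation box:
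\begin{equation}\label{e.compare}
\text{if }\vol_P(A)\le\kappa\vol_P(A')\text{ for every plaque }P,\text{ then }\mu(A)\le C\kappa\,\mu(A').
\end{equation}

\subsection{Comparison of balls}
The sets $V_n$ in the next proof are a simple form of the juliennes of Pugh--Shub and Burns--Wilkinson \cite{BW}. A direct estimate of second differences takes the place of the smoothness of center holonomies.

\begin{lemma}\label{l.balls}
There are $\delta,C>0$ such that, if $y\in\cF^s_\delta(x)$, then $\mu(B(y,r))\le C\mu(B(x,Cr))$ for all sufficiently small $r>0$.
\end{lemma}

\begin{proof}
Take a smooth metric in which the three bundles are almost orthogonal. By center bunching, there are continuous positive functions $a,b,c$ with
$$
\|Df|_{E^s}\|<a<1,\quad b<\mm(Df|_{E^{cu}}),\quad\max\{1,\|Df|_{E^{cs}}\|\}<c<\mm(Df|_{E^u}),\quad ac<b.
$$
In particular $a<b<c$. Put $x_k=f^kx$ and $a_k=\prod_{j<k}a(x_j)$, and define $b_k,c_k$ in the same way. The bounds given by $a(x_k)$, $b(x_k)$, $c(x_k)$ remain valid on a ball of uniform radius around $x_k$, and for vectors in thin cones around the bundles. We take $\vep$ and $\delta$ much smaller than this radius. The constants $C$ below do not depend on $n$, $\vep$ or $\delta$.

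Let $n$ be large and $r_n=1/c_n$. For $p\in\{x,y\}$ put
$$
V_n(p,\vep)=\{z:d(f^kz,f^kp)\le\vep c_k/c_n\text{ for }0\le k\le n\}\subset \overline{B(p,\vep r_n)}.
$$
For $z\in V_n(p,C\vep)$ we have $d(f^kz,x_k)\le C\vep c_k/c_n+\delta a_k$. By H\"older continuity, the unstable Jacobian of $f^n$ at $z$ is then comparable to $J_n=|\det Df^n|_{E^u(x)}|$. Write $u=\dim E^u$ and $q_n=r_n^uJ_n$.

\emph{Step 1. We have}
\begin{equation}\label{e.step1}
\mu(B(y,\vep r_n))\le Cq_n\,\mu(V_n(y,C\vep)),\qquad q_n\,\mu(V_n(x,\vep))\le C\mu(B(x,2\vep r_n)).
\end{equation}
Consider an unstable plaque that meets $B(y,\vep r_n)$. It meets this ball in volume at most $C(\vep r_n)^u$. It cuts the center-stable plaque of $y$ at a point $z$ with $d(z,y)\le C\vep r_n$. Center-stable plaques are expanded by at most $c(x_k)$ at time $k$, so $z\in V_n(y,C\vep)$. Unstable leaves are expanded by at least $c(x_k)$, so $f^{-n}(\cF^u_\vep(f^nz))\subset V_n(y,C\vep)$. This disk has volume at least $\vep^u/(CJ_n)$, and \eqref{e.compare} gives the first inequality.

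Now consider an unstable plaque that meets $V_n(x,\vep)$. The image of the intersection under $f^n$ lies in an unstable ball of radius $C\vep$, so the intersection has volume at most $C\vep^u/J_n$. The same plaque meets $B(x,2\vep r_n)$ in volume at least $(\vep r_n)^u/C$. This gives the second inequality.

\emph{Step 2. We have}
\begin{equation}\label{e.step2}
\mu(V_n(y,\vep))\le C\mu(V_n(x,C\vep)).
\end{equation}
Take $z\in V_n(y,\vep)$. Let $z'$ be the point where the local stable leaf of $z$ cuts the disk $\exp_x(E^{cu}_x)$. We claim that $z'\in V_n(x,C\vep)$.

Let $F_k$ be the expression of $f$ in the exponential charts at $x_k$ and $x_{k+1}$. Let $Y_k,Z_k,Z'_k$ be the coordinates of $f^ky,f^kz,f^kz'$. Then, for $0\le k\le n$,
$$
|Y_k|+|Z'_k-Z_k|\le C\delta a_k,\qquad |Z_k-Y_k|\le C\vep c_k/c_n.
$$
Put $W_k=Z'_k-(Z_k-Y_k)$. Since $F_k(0)=0$,
$$
W_{k+1}=\big[F_k(Z'_k)-F_k(Z_k-Y_k)\big]-\big[F_k(Z_k)-F_k(Z_k-Y_k)-F_k(Y_k)+F_k(0)\big].
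$$
The first bracket is $Df(x_k)W_k+O((\vep+\delta)|W_k|)$. The second is a second difference of a $C^2$ map, so it is $O(|Y_k|\,|Z_k-Y_k|)$. As $a_kc_k\le b_k$, the vectors $v_k=c_nW_k/b_k$ satisfy
$$
v_{k+1}=b(x_k)^{-1}Df(x_k)v_k+O\big((\vep+\delta)|v_k|\big)+O(\vep).
$$
The linear map $b(x_k)^{-1}Df(x_k)$ contracts $E^s$ by a uniform factor $\kappa<1$ and expands $E^{cu}$ by at least $\kappa^{-1}$. At the two ends, $|v_0^s|\le C\vep$ because $Z'_0\in E^{cu}_x$, and $|v_n|\le Ca_nc_n/b_n\le\vep$ because $n$ is large.

Let $m$ be the maximum of the numbers $|v_k^s|$ and $|v_k^{cu}|$, $0\le k\le n$. If it is attained by $v_0^s$ or $v_n^{cu}$, then $m\le C\vep$. Otherwise the recurrence gives $m\le(\kappa+C(\vep+\delta))m+C\vep$, and again $m\le C\vep$. Hence $|W_k|\le C\vep b_k/c_n\le C\vep c_k/c_n$, which proves the claim.

Thus a stable plaque that meets $V_n(y,\vep)$ contains a disk $\cF^s_{\vep r_n}(z')\subset V_n(x,C\vep)$. It meets $V_n(y,\vep)$ in volume at most $C(\vep r_n)^{\dim E^s}$. Now \eqref{e.compare} gives \eqref{e.step2}.

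Combining \eqref{e.step1} and \eqref{e.step2}, we get $\mu(B(y,\vep r_n))\le C\mu(B(x,C\vep r_n))$ for all large $n$. Since $r_n\to0$ and $r_n/r_{n+1}$ is bounded, the lemma follows.
\end{proof}

\subsection{Uniqueness and large deviations}

\begin{proof}[Proof of Theorem~\ref{m.su}]
Consider the set of points $x$ with
$$
\limsup_{r\to0}\mu(B(x,r))/r^{\dim M}<\infty.
$$
By the differentiation theorem it has full volume. By Lemma~\ref{l.balls}, applied to $f$ and $f^{-1}$, it is saturated by both strong foliations. By accessibility it is all of $M$. The singular part of a measure has infinite density at almost all of its points, so $\mu\ll\vol$. The volume is ergodic \cite{BW}, hence $\mu=\vol$.

Let $\mathcal K$ be the compact set of probability measures $\eta$ on $M$ with $|\int\phi\,d\eta-\int\phi\,d\vol|\ge\vep$. Each $\eta\in\mathcal K$ lies outside one of the compact convex sets $\Gibbs^u(f)$ and $\Gibbs^u(f^{-1})$. So a Lipschitz function strictly separates a neighborhood of $\eta$ from that set. Cover $\mathcal K$ by finitely many such neighborhoods, and apply Proposition~\ref{p.Gibbs}(3) to $f$ or to $f^{-1}$ for each of them. In the second case we use that $\vol$ is invariant, and that the forward empirical measure of $x$ at time $n$ is the backward one of $f^{n-1}x$. It follows that the set of points whose $n$-th empirical measure lies in $\mathcal K$ has exponentially small volume.
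\end{proof}

\section{Measures with small entropy defect}\label{s.spread}

Let $\nu$ be an ergodic hyperbolic measure. In this section $\cW$ is one of two laminations:
\begin{itemize}
\item the strong unstable foliation $\cF^u$;
\item the Pesin unstable lamination of $\nu$, assuming that the unstable space of $\nu$ is the bundle $E^+$ of a fixed dominated splitting $TM=E^-\oplus E^+$.
\end{itemize}
In both cases the Jacobian $J$ of $f$ along the leaves is the restriction of a $\theta$-H\"older function on $M$, for some $\theta\in(0,1]$. By Proposition~\ref{p.entropy}(1),
\begin{equation}\label{e.defect}
\int\log J\,d\nu-h_\nu(f,\cW)\le\Delta(\nu).
\end{equation}

The functions below are bounded, measurable, and defined on an invariant union of leaves of full $\nu$-measure. For $y,z$ in the same leaf put
$$
\Sigma(y,z)=\sum_{j\ge1}d_\cW(f^{-j}y,f^{-j}z)^\theta.
$$
We call $\Phi$ \emph{$L$-regular} if $|\Phi|\le L$ and, for all such $y,z$,
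$$
\sum_{j\ge1}|\Phi(f^{-j}y)-\Phi(f^{-j}z)|\le L\,\Sigma(y,z).
$$
Bounded functions that are uniformly $\theta$-H\"older along the leaves are regular. Sums and products of regular functions are regular.

Fix $C_1,\chi,\rho>0$. A point $z$ is \emph{good} if $\cW_{2\rho}(z)$ has volume at most $C_1$ and $\|Df^{-k}|_{T_y\cW}\|\le C_1e^{-\chi k}$ for all $y\in\cW_{2\rho}(z)$ and $k\ge0$.

\begin{proposition}\label{p.spread}
There is a constant $K$, independent of $\nu$ and $L$, with the following property. Let $w,\psi,\bar\psi$ be non-negative functions with $w\le C_1$. Suppose that whenever $w(z)>0$, the point $z$ is good and
$$
\bar\psi(z)\le\int_{\cW_\rho(z)}\psi\,d\vol_\cW.
$$
If $\Phi=w\bar\psi-K\psi$ is $L$-regular, then
$$
\int\Phi\,d\nu\le\frac{\Delta(\nu)}{t}+tL^2\qquad\text{for }0<t\le\frac{\min\{1,\chi/3\}}{L}.
$$
In particular, if $\Delta(\nu_n)\to0$ and the corresponding functions $\Phi_n$ are $L$-regular with the same $L$, then $\limsup_n\int\Phi_n\,d\nu_n\le0$.
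\end{proposition}

\begin{proof}
As in the theory of large deviations, we estimate from both sides the integrals
$$
Z_k=\int_De^{tS_k\Phi}\,d\vol_\cW,
$$
where $D$ is a suitable compact piece of a leaf. Put $\Psi=t\Phi-\log J$. Since $tL\le1$, the function $\Psi$ is regular with a constant that does not depend on $L$.

\emph{Lower bound.} Take $\xi$ as in Section~\ref{s.pre}. Let $\xi_k=f^{-k}\xi$ and $h=h_\nu(f,\cW)$, and let $\nu_x$ be the conditional measure on $\xi(x)$. Choose $c>0$ so that the set
$$
G=\Big\{x:\vol_\cW(\xi(x))\ge c\ \text{ and }\sup_{y\in\xi(x)}\Sigma(x,y)\le1/c\Big\}
$$
has measure larger than $3/4$. The function $-\log\nu_x(\xi_k(x))$ is a Birkhoff sum of a function with integral $h$. So there are $\vep_k\to0$ such that, for large $k$, the set $G_k$ of points $x\in f^{-k}G$ with
$$
\nu_x(\xi_k(x))\le e^{-k(h-\vep_k)}\quad\text{and}\quad S_k\Psi(x)\ge k\Big(\int\Psi\,d\nu-\vep_k\Big)
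$$
has measure larger than $1/2$. The set of $p$ with $\nu_p(G_k)\ge1/4$ then has measure at least $1/4$. Hence there is a typical point $p$ such that $\nu_p(G_k)\ge1/4$ for infinitely many $k$.

For these $k$, at least $\frac14e^{k(h-\vep_k)}$ atoms of $\xi_k$ inside $\xi(p)$ meet $G_k$. For $x\in G_k$, a change of variables gives
$$
\int_{\xi_k(x)}e^{tS_k\Phi}\,d\vol_\cW=\int_{\xi(f^kx)}\exp\sum_{j=1}^k\Psi(f^{-j}y)\,d\vol_\cW(y)\ge c'e^{S_k\Psi(x)},
$$
with $c'>0$ independent of $k$ and $x$. Let $D\subset\cW(p)$ be a compact domain with $C^1$ boundary that contains $\xi(p)$. Summing over the atoms and using \eqref{e.defect}, we get
\begin{equation}\label{e.lower}
\limsup_k\frac1k\log Z_k\ge t\int\Phi\,d\nu-\Delta(\nu).
\end{equation}

\emph{Upper bound.} Let $\pi_k$ be the image under $f^k$ of $Z_k^{-1}e^{tS_k\Phi}\vol_D$. It is a probability measure on $f^kD$ with density
$$
\varrho_k=Z_k^{-1}\exp\sum_{j=1}^k\Psi\circ f^{-j}.
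$$
Since $e^s\le1+s+s^2$ for $|s|\le1$,
\begin{equation}\label{e.ratio}
\frac{Z_{k+1}}{Z_k}=\int e^{t\Phi}\,d\pi_k\le\exp\Big(t\int\Phi\,d\pi_k+t^2L^2\Big).
\end{equation}

Let $B_k$ be the set of good points $z\in f^kD$ with $\cW_\rho(z)\not\subset f^kD$. The set $f^{-k}B_k$ lies within distance $C_1\rho e^{-\chi k}$ of $\partial D$. Hence $\pi_k(B_k)=O(e^{(2tL-\chi)k})$, which tends to zero.

If $z\in f^kD\setminus B_k$ is good and $y\in\cW_\rho(z)$, then $\Sigma(y,z)$ is bounded in terms of $C_1,\chi,\rho,\theta$. So $\varrho_k(z)\le C_2\varrho_k(y)$, with $C_2$ independent of $\nu$ and $L$. For a given $y$, the good points $z$ with $y\in\cW_\rho(z)$ all lie in $\cW_{2\rho}(z_0)$, where $z_0$ is any one of them. They therefore form a set of volume at most $C_1$. By Fubini's theorem,
$$
\int w\bar\psi\,d\pi_k\le C_1^2C_2\int\psi\,d\pi_k+O(\pi_k(B_k)).
$$
Take $K=C_1^2C_2$. Then $\limsup_k\int\Phi\,d\pi_k\le0$, and \eqref{e.ratio} gives $\limsup_k\frac1k\log Z_k\le t^2L^2$. Comparing this with \eqref{e.lower} finishes the proof.
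\end{proof}

\section{Proof of Theorem~\ref{m.dense}}\label{s.dense}

\subsection{Blenders}
A \emph{horseshoe} is an infinite, transitive, locally maximal, totally disconnected hyperbolic set. We use the main construction of \cite{ACW} in the following form.

\begin{theorem}[{\cite[Theorem A$'$ and its proof]{ACW}}]\label{t.ACW}
For every $r>1$ there is a $C^1$ open and dense subset of $\PH^r_{\vol}(M)$ whose elements $f$ have the following properties:
\begin{itemize}
\item[(1)] $f$ is accessible and $\vol$ is Bernoulli;
\item[(2)] $f$ is non-uniformly Anosov, with a dominated splitting $TM=E^-\oplus E^+$;
\item[(3)] there are a horseshoe $\Lambda$ with stable bundle $E^-$, a number $R>0$, and non-empty open sets $U^u,U^s$, such that $\cF^u_R(z)$ meets $W^s(\Lambda)$ for all $z\in U^u$, and $\cF^s_R(z)$ meets $W^u(\Lambda)$ for all $z\in U^s$.
\end{itemize}
\end{theorem}

The accessibility comes from \cite{DW}. The set $\Lambda$ is the superblender obtained from Theorems B$'$ and C of \cite{ACW}. It approximates the volume, so it has the same index. Item (3) is the defining property of a blender, applied to the strong leaves, and it persists under $C^1$ perturbations.

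For the rest of this section $f$ satisfies (1)--(3). These properties also hold for $f^{-1}$. The next lemma is the usual way in which blenders enter the Hopf argument \cite{RRTU,ACW}.

\begin{lemma}\label{l.blender}
Let $D$ be an open disk of dimension $\dim E^+$, tangent to $E^+$. Suppose that $D$ contains a neighborhood of $z$ in $\cF^u(z)$, for some point $z$ whose forward orbit is dense. Then $\vol_D(\cB(\vol))>0$.
\end{lemma}

\begin{proof}
There is $n$ such that $f^nz\in U^u$ and $f^nD\supset\cF^u_R(f^nz)$. So $f^nD$ meets $W^s(\Lambda)$, and the intersection is transverse by domination. Fix a periodic point $q\in\Lambda$. Its stable manifolds accumulate on every stable manifold of $\Lambda$, so $f^nD$ meets $W^s(\Orb(q))$ transversally.

For almost every $x$, the backward orbit of $x$ enters $U^s$. The Pesin stable manifold $W^s(x)$ contains $\cF^s(x)$ and is tangent to $E^-$. So it meets $W^u(\Lambda)$ transversally, and hence also $W^u(\Orb(q))$. By the inclination lemma, some iterate of $D$ meets $W^s(x)$ transversally. One iterate of $D$ does so for a positive volume set of points $x\in\cB(\vol)$. The basin is invariant and saturated by stable manifolds, and the Pesin stable lamination is absolutely continuous. The lemma follows.
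\end{proof}

\subsection{Hyperbolic times}
Put $\lambda_N(z)=\frac1N\log\mm(Df^N|_{E^+(z)})$. For $N\ge1$ and $\chi>0$, to be chosen later, define
$$
g=\lambda_N-2\chi,\qquad I(z)=\inf_{k\ge1}\sum_{j=1}^kg(f^{-j}z),\qquad\cH=\{I\ge0\}.
$$
The function $g$ is H\"older and the set $\cH$ is compact. Let $\cD$ be a plaque family for $E^+$. The following is the contraction property of hyperbolic times \cite[Lemma 2.7]{ABV}.

\begin{lemma}\label{l.hyp}
There are $C_1,\rho>0$ such that, for $z\in\cH$, the disk $\cD_{3\rho}(z)$ is tangent to $E^+$, has volume at most $C_1$, and satisfies $\|Df^{-k}|_{E^+(y)}\|\le C_1e^{-\chi k}$ for all $y\in\cD_{3\rho}(z)$ and $k\ge0$.
\end{lemma}

\begin{proof}
Average over the $N$ ways of cutting an orbit segment into blocks of length $N$. By submultiplicativity,
$$
\log\|Df^{-k}|_{E^+(z)}\|\le-\sum_{j=1}^k\lambda_N(f^{-j}z)+C_N\le-2\chi k+C_N.
$$
By uniform continuity, the same bound holds on the tangent spaces of the plaque with an additional error $\chi k$, as long as its backward iterates stay small. That bound in turn keeps them small. So for small $\rho$ it holds for all $k$, by induction. The backward iterates stay tangent to a cone around $E^+$, hence the plaque is tangent to $E^+$.
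\end{proof}

Let $\nu$ be an ergodic hyperbolic measure with the index of $\vol$, and $\cW$ its Pesin unstable lamination. If $z\in\cH$ lies on a leaf of $\cW$, then $\cD_{3\rho}(z)$ is contained in that leaf and has the same dimension. So $\cD_s(z)=\cW_s(z)$ for $s\le2\rho$, and $z$ is good in the sense of Section~\ref{s.spread}.

The indicator function of $\cH$ is not regular. We replace it by the weight
$$
w=I^+,
$$
where $s^\pm=\max\{\pm s,0\}$. It vanishes outside $\cH$.

\begin{lemma}\label{l.weight}
Suppose that $\int g\,d\nu>0$. Then $w\le g^+\circ f^{-1}$ and $\int w\,d\nu=\int g\,d\nu$. Moreover, $w$ is regular along $\cW$, with a constant that depends only on $g$.
\end{lemma}

\begin{proof}
By Birkhoff's theorem $I$ is finite almost everywhere, hence on almost every whole leaf. From the definition,
\begin{equation}\label{e.rec}
I\circ f=g-I^-.
\end{equation}
This gives $w\circ f\le g^+$ and $w\circ f-g=I^-\circ f-I^-$. A bounded measurable coboundary has zero integral, so $\int w\,d\nu=\int g\,d\nu$.

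Let $y,z$ be in the same leaf. Put $y_j=f^{-j}y$, $z_j=f^{-j}z$ and $e_j=|I^-(y_j)-I^-(z_j)|$. Using \eqref{e.rec} and the identity $|s^+-t^+|+|s^--t^-|=|s-t|$, we find
$$
|w(y_{j-1})-w(z_{j-1})|+e_{j-1}\le|g(y_j)-g(z_j)|+e_j.
$$
Also $e_j\le\sum_{i>j}|g(y_i)-g(z_i)|$, which tends to zero. Summing over $j$, we get
$$
\sum_{j\ge0}|w(y_j)-w(z_j)|\le\sum_{j\ge1}|g(y_j)-g(z_j)|,
$$
and $g$ is H\"older.
\end{proof}

\subsection{Convergence of almost Pesin sequences}
Splitting a limit measure into a hyperbolic part and a remainder is an idea from \cite{BCS0,Bu}. Here domination ensures that, if the limit is not the volume, then its singular part carries hyperbolic times for $f$ or for $f^{-1}$.

\begin{proposition}\label{p.conv}
Every almost Pesin sequence converges to $\vol$.
\end{proposition}

\begin{proof}
We may assume that $\nu_n\to\mu$. By Lemma~\ref{l.limit}, $\mu$ is a Gibbs $su$-state. Write $\mu=\beta\vol+\mu_1$, where $\mu_1$ is invariant and singular. Then $\mu_1$ gives zero measure to $\cB(\vol)$. Suppose that $\mu_1\ne0$.

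\emph{Step 1: choice of $g$.} Let $\lambda_{\min}$ be the smallest exponent on $E^+$, and $\lambda_{\max}$ the largest exponent on $E^-$. By domination $\lambda_{\min}>\lambda_{\max}$. Hence $\int\lambda_{\min}\,d\mu_1>0$ or $\int\lambda_{\max}\,d\mu_1<0$. Replacing $f$ by $f^{-1}$ if needed, we assume the first.

Fix $\chi>0$ such that $\int(\lambda_{\min}-2\chi)\,d\mu_1>0$ and $\lambda_{\min}>2\chi$ at $\vol$-almost every point. The functions $\lambda_N$ are uniformly bounded and converge to $\lambda_{\min}$ almost everywhere, for every invariant measure. So we can fix $N$ with $\int g\,d\mu_1>\int g^-\,d\vol$. It follows that
\begin{equation}\label{e.mass}
\int g\,d\mu>\beta\int g^+\,d\vol\ge0.
\end{equation}

\emph{Step 2: the hyperbolic part of $\mu$.} For large $n$ we have $\int g\,d\nu_n>0$, so Lemma~\ref{l.weight} applies. Passing to a subsequence, the measures $w\nu_n$ converge to a measure $\mu_w$ supported on $\cH$, with
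$$
\mu_w\le(g^+\circ f^{-1})\,\mu,\qquad\mu_w(M)=\int g\,d\mu.
$$
In particular $\mu_w(\cB(\vol))\le\beta\int g^+\,d\vol$. By \eqref{e.mass},
\begin{equation}\label{e.outside}
\mu_w(M\setminus\cB(\vol))>0.
\end{equation}
For $\nu_n$-almost every $z\in\cH$, the leaf $\cF^u(z)$ lies in the Pesin unstable manifold, so $\cF^u_{\rho/2}(z)\subset\cD_{\rho/2}(z)$. By continuity, $\cF^u_{\rho/2}(z)\subset\cD_\rho(z)$ for every $z$ in the support of $\mu_w$.

\emph{Step 3: spreading.} Let $\psi\ge0$ be Lipschitz on $M$. The function $z\mapsto\int\psi\,d\vol_{\cD_\rho(z)}$ is bounded and lower semi-continuous. So it is an increasing limit of Lipschitz functions $\bar\psi\ge0$. Enlarge $C_1$ so that $w\le C_1$. For each such $\bar\psi$, the function $w\bar\psi-K\psi$ is regular, uniformly in $n$. Proposition~\ref{p.spread} gives $\int\bar\psi\,d\mu_w\le K\int\psi\,d\mu$. Therefore
\begin{equation}\label{e.spread}
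\int\vol_{\cD_\rho(z)}\,d\mu_w(z)\le K\mu.
\end{equation}

\emph{Step 4: the Hopf argument.} Let $Y$ be the set of points $y$ whose forward and backward empirical measures converge to one and the same ergodic Gibbs $su$-state $\mu_y$. Then $\mu(Y)=1$. By \eqref{e.outside} and \eqref{e.spread}, there is $z\in Y\setminus\cB(\vol)$ in the support of $\mu_w$ such that Lebesgue almost every $y\in\cD_\rho(z)$ belongs to $Y$.

These points are backward asymptotic to $z$, so $\mu_y=\mu_z\ne\vol$. Thus $\cB(\vol)$ has zero measure in $\cD_\rho(z)$. On the other hand $\mu_z$ has full support, by accessibility, so the forward orbit of $z$ is dense. This contradicts Lemma~\ref{l.blender}. Hence $\mu_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.dense}]
Let $f$ belong to the open and dense set of Theorem~\ref{t.ACW}. It is non-uniformly Anosov, and all its iterates are ergodic. By Propositions~\ref{p.conv} and~\ref{p.criterion}, it is exponentially mixing.
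\end{proof}

\section{Proof of Theorem~\ref{m.access}}\label{s.access}

\subsection{Center exponents with the same sign}
Replacing $f$ by $f^{-1}$ if needed, we assume that the center exponents are negative on a set of positive volume. We show that $\vol$ is the only Gibbs $su$-state, by the argument of Burns, Dolgopyat and Pesin \cite{BDP}.

By Pesin's theorem, $\vol$ has an ergodic component $\mu_0$ of positive volume with negative center exponents. Take a Pesin block of positive volume inside $\cB(\mu_0)$, and a small ball $O$ around one of its density points. The local stable manifolds of the block have uniform size and dimension $\dim E^{cs}$. By absolute continuity, every local unstable leaf through $O$ meets $\cB(\mu_0)$ in a set of positive measure.

Let $\mu$ be an ergodic Gibbs $su$-state. It has full support, so $\mu(O)>0$. By Proposition~\ref{p.Gibbs}(2), for $\mu$-almost every $z\in O$, Lebesgue almost every point of the local unstable leaf of $z$ lies in $\cB(\mu)$. Hence $\mu=\mu_0$. So $\mu_0$ is the only Gibbs $su$-state, and it equals $\vol$.

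In particular $\vol$ is ergodic, and the same argument applies to every $f^k$. The map $f$ is non-uniformly Anosov, with $E^-=E^{cs}$ and $E^+=E^u$. Lemma~\ref{l.limit} and Proposition~\ref{p.criterion} now prove item (a).

\subsection{Dominated Oseledets splitting}
In cases (b) and (c) all the iterates of $f$ are ergodic \cite{BW}. By Lemma~\ref{l.limit} and Theorem~\ref{m.su}, every almost Pesin sequence converges to $\vol$. So item (b) follows from Proposition~\ref{p.criterion}.

\subsection{Two dimensional center}
By item (a), we may assume that the center exponents of $\vol$ satisfy $\lambda^-<0<\lambda^+$. We use two known results on accessible, center bunched maps in $\PH^2_{\vol}(M)$.

First, $Df|_{E^c}$ has invariant holonomies \cite[Theorem 1.2]{S}. For $*\in\{s,u\}$ and $y\in\cF^*(z)$, these are isomorphisms $H^*_{z,y}:E^c_z\to E^c_y$. They depend continuously on $(z,y)$ in local leaves, satisfy $H^*_{y,x}H^*_{z,y}=H^*_{z,x}$, and commute with $Df$.

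Second, a measurable section of $\PP E^c$ which is invariant under both holonomies on a set of full volume agrees almost everywhere with a continuous section \cite[Theorem D]{ASV}.

For a hyperbolic measure with the index of $\vol$, let $e^\pm(z)=E^\pm(z)\cap E^c_z$. The line $e^+(z)$ is the only center direction that is exponentially contracted in the past. So $e^+$ extends to an $H^u$-invariant section over whole unstable leaves. In the same way $e^-$ is $H^s$-invariant.

Let $(\nu_n)$ be an almost Pesin sequence, and $\hat\nu_n$ the lift of $\nu_n$ to $\PP E^c$ by $e^+$. Let $\hat\mu$ be a limit of $(\hat\nu_n)$. It is invariant and projects to $\vol$, so
$$
\hat\mu=(1-\beta)\,(e^+)_*\vol+\beta\,(e^-)_*\vol
$$
for some $\beta\in[0,1]$.

\begin{lemma}\label{l.beta}
We have $\beta=0$.
\end{lemma}

\begin{proof}
Suppose that $\beta>0$. We apply Proposition~\ref{p.spread} with $\cW=\cF^u$ and $w=1$. For suitable constants, every point is good.

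The holonomy $H^u$ lifts the unstable leaves to $\PP E^c$. A continuous function $\varphi\ge0$ on $\PP E^c$ is the uniform limit from below, as $\ell\to\infty$, of the continuous functions
$$
(z,e)\mapsto\inf_{y\in\cF^u(z)}\big[\varphi(y,H^u_{z,y}e)+\ell\,d_{\cF^u}(z,y)\big],
$$
which are Lipschitz along the lifted leaves. Let $\psi,\bar\psi\ge0$ be continuous on $\PP E^c$ and Lipschitz along the lifted leaves, with
$$
\bar\psi(z,e)\le\int_{\cF^u_\rho(z)}\psi(y,H^u_{z,y}e)\,d\vol_{\cF^u}(y).
$$
Since $e^+$ is $H^u$-invariant, the functions $\psi(z,e^+(z))$ and $\bar\psi(z,e^+(z))$ satisfy the hypotheses of Proposition~\ref{p.spread}, uniformly in $n$. Hence $\int\bar\psi\,d\hat\mu\le K\int\psi\,d\hat\mu$. By approximation, for every continuous $\psi\ge0$,
$$
\int\!\!\int_{\cF^u_\rho(z)}\psi(y,H^u_{z,y}e)\,d\vol_{\cF^u}(y)\,d\hat\mu(z,e)\le K\int\psi\,d\hat\mu.
$$

The measure $\hat\mu$ is carried by the graphs of $e^+$ and $e^-$, and $\beta>0$. So for almost every $z$ and almost every $y\in\cF^u_\rho(z)$, the line $H^u_{z,y}e^-(z)$ is $e^+(y)$ or $e^-(y)$. It cannot be $e^+(y)=H^u_{z,y}e^+(z)$, because $H^u_{z,y}$ is injective. Iterating by $f$, we see that for almost every $z$ the equality $H^u_{z,y}e^-(z)=e^-(y)$ holds for almost every $y\in\cF^u(z)$. Thus $e^-$ is $H^u$-invariant on a set of full volume. It is also $H^s$-invariant, so it agrees almost everywhere with a continuous line field $L\subset E^c$. By continuity, $L$ is $Df$-invariant.

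The center exponents of an ergodic measure are then the integrals of the continuous functions $\log\|Df|_L\|$ and $\log\|Df|_{E^c/L}\|$. Since $\nu_n\to\vol$, the top center exponent of $\nu_n$ converges to $\lambda^+$. But this exponent equals $\int\log\|Df|_e\|\,d\hat\nu_n(z,e)$, which converges along our subsequence to $(1-\beta)\lambda^++\beta\lambda^-<\lambda^+$. This is a contradiction.
\end{proof}

Since $E^+=e^+\oplus E^u$, the lemma shows that $\nu_n^+\to\vol^+$. Applied to $f^{-1}$, it shows that $\nu_n^-\to\vol^-$. Item (c) follows from Proposition~\ref{p.criterion}, and the proof of Theorem~\ref{m.access} is complete.

\section{Proof of Theorem~\ref{m.example}}\label{s.example}

Ruelle's slowly mixing Axiom A flows \cite{R} use a locally constant roof function. We reproduce this effect over a torus by concentrating the non-integrability of $E^s\oplus E^u$ on a horseshoe.

\subsection{The construction}
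Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^N$, acting on $\TT^2$, and let $\lambda$ be its expanding eigenvalue. Fix a small closed square $Q$ with sides along the eigendirections. The unstable foliation is minimal, so for large $N$ the thin rectangle $AQ$ crosses $Q$ completely a number of times proportional to $\lambda$. We can therefore fix $N$ and an integer $q$ with
$$
\lambda^{1+\alpha}\le q^2,\qquad\kappa:=2q/\lambda<1,
$$
and $2q$ disjoint closed strips of $Q$ that $A$ maps onto complete crossings. Let $S$ be the union of these strips. The set
$$
K_n=\bigcap_{j=-n}^{n-1}A^{-j}S
$$
consists of $(2q)^{2n}$ disjoint squares with sides proportional to $\lambda^{-n}$. It has area $O(\kappa^{2n})$, and $A^{-1}K_n\subset K_{n-1}$. The intersection of the $K_n$ is a full shift on $2q$ symbols.

Split the symbols into two groups of $q$. Let $\mu_1,\mu_2$ be the uniform Bernoulli measures of the two groups, and put $\Omega=q^2(\mu_1-\mu_2)$. This signed measure is invariant and has total mass zero. It gives each square of $K_n$ mass $0$ or $\pm q^{2-2n}$. A ball of radius $\lambda^{-n}$ meets a bounded number of these squares, so
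\begin{equation}\label{e.frostman}
|\Omega|(B(x,r))\le Cr^{1+\alpha}.
\end{equation}

Solve $d\omega=\Omega$ for a $1$-form $\omega$ by convolving with the rotated gradient of the Green function. This kernel is $O(|x|^{-1})$ and its derivative is $O(|x|^{-2})$. Summing over dyadic annuli and using \eqref{e.frostman}, we see that $\omega$ is $\alpha$-H\"older.

Take loops $\gamma_1,\gamma_2$ that generate $H_1(\TT^2)$ and avoid $Q$. After adding a constant form, we may assume that $\omega$ has zero integral on both. The homology of $\TT^2\setminus K_n$ is generated by $\gamma_1,\gamma_2$ and loops around the squares. Hence
\begin{equation}\label{e.periods}
\int_\gamma\omega\in q^{2-2n}\ZZ\quad\text{for every loop }\gamma\subset\TT^2\setminus K_n.
\end{equation}
The form $A^*\omega-\omega$ is closed, since $\Omega$ is invariant. Its periods $\int_{A\gamma_i}\omega$ are integers, because $A\gamma_i$ avoids $K_1\subset AQ$. So $A^*\omega-\omega=d\tau$ for a $C^{1+\alpha}$ map $\tau:\TT^2\to\RR/\ZZ$. Define
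$$
F(x,t)=(Ax,t+\tau(x)).
$$
This map belongs to $\PH^{1+\alpha}_{\vol}(\TT^3)$, and its center leaves are the vertical circles. The continuous form $dt-\omega$ is $F$-invariant, so its kernel is $E^s\oplus E^u$.

\subsection{Accessibility}
Let $R$ be a rectangle with sides along the eigendirections. Lifting $\partial R$ to the strong leaves of $F$ changes $t$ by $\int_{\partial R}\omega=\Omega(R)$. By \eqref{e.frostman}, $\Omega$ gives no mass to segments, so $\Omega(R)$ depends continuously on $R$. It is non-zero for some $R$, and tends to zero when $R$ shrinks to a point.

The displacements in $t$ produced by closed stable-unstable paths in $\TT^2$ form a subgroup of $\RR/\ZZ$, which does not depend on the base point. We have just seen that it contains an interval. So it is the whole circle, and $F$ is accessible.

\subsection{Slow mixing}
By \eqref{e.periods}, the function
$$
v_n(x,t)=\exp\Big(2\pi i\,q^{2n}\Big(t-\int_{x_0}^x\omega\Big)\Big)
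$$
is well defined and $C^1$ for $x\notin K_n$. Here $x_0\notin Q$ is fixed and the path of integration avoids $K_n$. Its logarithmic derivative is $2\pi iq^{2n}(dt-\omega)$, which is $F$-invariant. The set $(\TT^2\setminus K_{n-1})\times\RR/\ZZ$ is connected, and both $v_n$ and $v_n\circ F$ are defined on it. So on this set $v_n\circ F=\zeta_nv_n$, for a constant $\zeta_n$ of modulus one.

Let $\sigma_n:\TT^2\to[0,1]$ be $2\lambda^n$-Lipschitz, equal to $0$ within distance $\lambda^{-n}/2$ of $K_n$, and equal to $1$ at distance at least $\lambda^{-n}$ from $K_n$. Put $\phi_n=\sigma_nv_n$. Then $\phi_n$ has zero mean and Lipschitz norm $O(\lambda^{2n})$. Outside a set of volume $O(\kappa^{2n})$ we have $|\phi_n|=1$ and $\phi_n\circ F=\zeta_n\phi_n$. Hence $\|\phi_n\circ F^k-\zeta_n^k\phi_n\|_{L^2}\le Ck\kappa^n$, and
$$
\Big|\int\overline{\phi_n}\,(\phi_n\circ F^k)\,d\vol\Big|\ge1-Ck\kappa^n\qquad\text{for }k\ge1.
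$$
Take $k=n^2$. The right side tends to $1$, while the estimate of Definition~\ref{d.mixing}, for any $\beta$, would bound the left side by $C\lambda^{4n}e^{-cn^2}$. So $F$ is not exponentially mixing, and Theorem~\ref{m.example} is proved.

\end{document}
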